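\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\GW}{GW}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\YY}{\mathfrak{Y}}
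\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\TT}{\mathfrak{T}}
\newcommand{\hX}{\widehat{\mathfrak{X}}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\wt}{\mathrm{w}}
\newcommand{\inv}{^{-1}}
\newcommand{\toto}{\rightrightarrows}

\begin{document}

\title{Duality for Non Abelian Gerbes with Arbitrary Band}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the gerbe duality (or decomposition) conjecture of Hellerman, Henriques, Pantev, Sharpe and Ando, in the Gromov--Witten form given to it by Tang and Tseng, for all gerbes with finite structure group over a smooth proper complex Deligne--Mumford stack with projective coarse space.
The Gromov--Witten theory of such a gerbe is that of a finite covering of its base, twisted by a flat abelian gerbe.
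The band is arbitrary, and the gerbe may itself carry a $B$-field.
The identity holds in every genus and at the level of virtual cycles.
In particular, the Gromov--Witten theory of ineffective orbifolds reduces to that of effective orbifolds with $B$-fields.
We obtain the same decomposition for quasimap invariants.
\end{abstract}

\tableofcontents

\section{Introduction}

Gerbes were introduced by Giraud \cite{Giraud} as the objects classified by non abelian cohomology in degree two.
The abelian ones have since become a standard tool of differential geometry \cite{Brylinski, Murray}.
An $S^1$-gerbe with connection and curving assigns a holonomy to every closed surface, and this holonomy is the $B$-field term in the action of a string.

Non abelian gerbes are harder to handle.
Their differential geometry was developed by Breen--Messing \cite{BM} and, in terms of Lie groupoid extensions, by Laurent-Gengoux--Sti\'enon--Xu \cite{LSX}.
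Two results of \cite{LSX} point in the same direction.
A $G$-gerbe with trivial band is induced from a gerbe for the center of $G$.
A $G$-gerbe over a manifold admits a curving only when its band is flat, which is read there as a sign that it cannot be far from abelian.
One would like an exact form of this principle which allows a non trivial band.
Which abelian object does a string see when it moves on a non abelian gerbe?

For finite $G$, an answer was proposed by Hellerman--Henriques--Pantev--Sharpe--Ando \cite{HHPSA}.
To a $G$-gerbe $\XX$ over an orbifold $\YY$ they attach a finite covering $\hX\to\YY$, whose fiber is the set of irreducible representations of $G$, and a flat $S^1$-gerbe $c$ on $\hX$.
They conjecture that string theory on $\XX$ is string theory on $\hX$ with $B$-field $c$.
Tang--Tseng \cite{TT1} studied this duality through groupoid extensions.
They proved it for categories of sheaves and for orbifold cohomology rings, and they stated it as a conjecture on Gromov--Witten invariants.
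A version in which $\XX$ already carries a $B$-field was proposed, for quotients by finite groups, by Robbins--Sharpe--Vandermeulen \cite{RSV}.

The Gromov--Witten conjecture is known in several cases.
Jarvis--Kimura \cite{JK} treated gerbes over a point, and \cite{TT1} treats gerbes over the classifying stack of a finite group.
Trivial gerbes, root gerbes and banded gerbes over schemes were studied by Andreini--Jiang--Tseng \cite{AJT1, AJT2, AJT3}, and toric stacky curves by Johnson \cite{Johnson}.
The strongest result, due to Tang--Tseng \cite{TT2}, covers all gerbes with \emph{trivial band} over smooth proper Deligne--Mumford stacks.
In that case the gerbe is induced from an abelian one, and $\hX$ is a disjoint union of copies of $\YY$.
Both facts fail for a general band, and to our knowledge the conjecture has remained open there.

The aim of this paper is to prove the conjecture with no hypothesis on the band.
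Let $\YY$ be a smooth proper Deligne--Mumford stack over $\C$ with projective coarse space, let $\XX\to\YY$ be a $G$-gerbe, and let $b$ be any $B$-field on $\XX$.
Write $\hX_k$ for the connected components of the dual, and $d_k$ for the dimension of the representations parametrized by $\hX_k$.
There is a canonical isomorphism $\Phi=(\Phi_k)$ between the state spaces of $(\XX,b)$ and $(\hX,c)$.
We show that
\begin{equation}\label{eq:intro}
\big\langle \alpha_1\psi^{j_1},\dots,\alpha_n\psi^{j_n}\big\rangle^{\XX,b}_{g,\beta}
=\sum_k\Big(\frac{d_k}{|G|}\Big)^{2-2g}
\big\langle \Phi_k(\alpha_1)\psi^{j_1},\dots,\Phi_k(\alpha_n)\psi^{j_n}\big\rangle^{\hX_k,c}_{g,\beta}
\end{equation}
for every genus $g$, every curve class $\beta$ of $\YY$ and all insertions.
In fact we prove an equality of homology classes on the moduli stack of stable maps to $\YY$ (Theorem~\ref{thm:main}).
The following table summarizes the correspondence.
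\begin{center}
\begin{tabular}{|c|c|}
\hline \textsc{Non abelian gerbe $\XX$} & \textsc{Abelian dual $(\hX,c)$}\\
\hline band & covering $\hX\to\YY$\\
non abelian 2-cocycle & flat abelian 2-cocycle $c$\\
weighted number of lifts of a surface & holonomy of $c$ along the surface\\
Gromov--Witten theory & Gromov--Witten theory twisted by $c$\\
genus parameter $\hbar$ & $\hbar\,|G|^2/d_k^2$ on $\hX_k$\\
\hline
\end{tabular}
\end{center}

We do not try to identify the moduli stack of maps to $\XX$.
Instead we show that, for \emph{any} proper \'etale morphism onto $\YY$, the push-forward of a Gromov--Witten class is governed by a topological quantity.
This is the weighted number of lifts of a smooth surface, obtained from the curve by opening up its nodes and markings.
Both $\XX$ and $\hX$ are proper and \'etale over $\YY$, so the conjecture becomes an identity about surfaces.
That identity descends from the formulas of Frobenius and Mednykh \cite{Mednykh} and from Dijkgraaf--Witten theory \cite{DW, FQ}.
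For trivial $b$ and aspherical surfaces it is essentially Turaev's count of the lifts of a homomorphism of a surface group \cite{Turaev}; we give a direct proof in the generality needed here.
Our comparison of virtual classes through root constructions follows the pattern of \cite{AJT1, AJT2, TT2}.

The paper is organized as follows.

Section 2 constructs the dual of a groupoid $G$-extension with $B$-field and compares the two state spaces.

Section 3 deals with surfaces. We express the weighted number of lifts of a surface to a gerbe through the holonomy of the dual.

Section 4 is about stable maps. We define Gromov--Witten classes in the presence of a $B$-field and compute their push-forward under a proper \'etale morphism.

Section 5 contains the duality theorem. We make it explicit for gerbes over manifolds in terms of non abelian 2-cocycles, and we extend it to quasimaps.

Sections 2 and 3 hold for differentiable stacks.
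Sections 4 and 5 use algebraic virtual classes, as does \cite{TT2}.
The conjecture is also posed in \cite{TT1} for symplectic orbifolds which need not be algebraic, and we do not construct or compare virtual classes in that setting.

\section{Gerbes with finite structure group and their duals}

Throughout, $G$ is a finite group.
For the trivial $B$-field, the constructions of this section are those of \cite{HHPSA, TT1}.

\subsection{Groupoid extensions and $B$-fields}

We follow the conventions of \cite{LSX}; in particular, a product $xx'$ of arrows is defined when $\bt(x)=\bs(x')$.
A \textbf{$G$-extension} is a morphism of Lie groupoids $X_1\xrightarrow{\phi}Y_1\toto M$ over the identity of $M$, such that $\phi$ is a covering map whose kernel is a bundle of groups with fiber $G$.
Up to Morita equivalence, this is the same thing as a $G$-gerbe $p:\XX\to\YY$ between the associated stacks.
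Its band is a principal $\Out(G)$-bundle over $\YY$.
We freely replace $M$ by an open covering, and so assume that its components are contractible.

\begin{defn}
A \textbf{$B$-field} $b$ on a Lie groupoid $X_1\toto M$ is a flat complex line bundle $\ell\to X_1$ together with flat associative isomorphisms $\ell_x\otimes\ell_{x'}\to\ell_{xx'}$.
\end{defn}

Equivalently, $b$ is a flat $\C^\times$-central extension of the groupoid.
Up to Morita equivalence, $B$-fields are classified by $H^2(\XX;\C^\times)$.
The line over a unit is $\C$, and a non zero $\xi\in\ell_x$ has an inverse $\xi\inv\in\ell_{x\inv}$.

Call an arrow $x$ a \textbf{loop} if $\bs(x)=\bt(x)$.
If $\XX$ is an orbifold, its loops and their conjugations form the inertia orbifold $I\XX$.
The lines $\ell_x$, with the action $\xi\mapsto\eta\xi\eta\inv$, define a flat line bundle $L_b$ on $I\XX$.
The \textbf{state space} of $(\XX,b)$ is
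\[ \cH(\XX,b)=H^\bullet(I\XX,L_b). \]
Its unit is the constant section $1$ on the identity loops.
When $\XX$ is a compact complex orbifold, the state space has the Chen--Ruan grading by degree and age \cite{CR}.
It also has the pairing $(\alpha,\alpha')=\int_{I\XX}\alpha\cup\iota^*\alpha'$, where $\iota$ inverts loops and we use the product $\ell_x\otimes\ell_{x\inv}\to\C$.

\subsection{The dual of a $G$-extension}\label{sec:dual}

Fix a $G$-extension $X_1\xrightarrow{\phi}Y_1\toto M$ and a $B$-field $b$ on $X_1$.
For $y\in Y_1$, set
\[ A_y=\bigoplus_{\phi(x)=y}\ell_x . \]
These spaces form a flat vector bundle on $Y_1$, with an associative product $A_y\otimes A_{y'}\to A_{yy'}$.
Over the unit at $m\in M$ we get a twisted group algebra $A_m$ of $G$, which is semisimple by Maschke's theorem.
For $\rho$ in the set $\Irr(A_m)$ of classes of simple modules, let $V_\rho$ be a representative, $d_\rho$ its dimension and $e_\rho\in A_m$ its central idempotent.

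\begin{lem}\label{lem:algebra}
\begin{enumerate}
\item The projection $\varepsilon:A_m\to\C$ onto the line over the unit is given by
$\varepsilon(a)=\sum_\rho \frac{d_\rho}{|G|}\Tr_{V_\rho}(a)$.
\item For $y\in Y_1$ and $\rho\in\Irr(A_{\bt(y)})$, the $A_{\bs(y)}$-module $A_y\otimes_{A_{\bt(y)}}V_\rho$ is simple of dimension $d_\rho$.
Denoting its class by $y\rho$, we obtain an action of the groupoid $Y_1$.
Moreover $e_{\rho'}A_ye_\rho=0$ unless $\rho'=y\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
The trace of the regular representation is $|G|\,\varepsilon$, which gives (1).
For (2), take a non zero $\xi\in\ell_x$ with $\phi(x)=y$.
Then $A_y=A_{\bs(y)}\xi=\xi A_{\bt(y)}$, and conjugation by $\xi$ is an isomorphism $A_{\bt(y)}\to A_{\bs(y)}$.
The module in question is $V_\rho$ transported by this isomorphism, so $\xi e_\rho\xi\inv=e_{y\rho}$.
All the assertions follow.
\end{proof}

The sets $\Irr(A_m)$ form a finite covering $\widehat M\to M$.
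Since the components of $M$ are contractible, we may choose the $V_\rho$ so that they form a flat bundle on $\widehat M$.

\begin{defn}
The \textbf{dual} of $(\XX,b)$ is the pair $(\hX,c)$ defined as follows.
The stack $\hX$ is presented by the action groupoid of $Y_1$ on $\widehat M$.
The $B$-field $c$ is given by the lines
\[ \widehat\ell_{(y,\rho)}=\Hom_{A_{\bs(y)}}\big(V_{y\rho},\,A_y\otimes_{A_{\bt(y)}}V_\rho\big), \]
with product $u\cdot u'=(1\otimes u')\circ u$.
\end{defn}

Thus $\hX\to\YY$ is a finite covering, and $d_\rho$ takes a constant value $d_k$ on each component $\hX_k$.
Another choice of the $V_\rho$ differs from the first by a flat line bundle on $\widehat M$, and gives an equivalent $B$-field.
The construction commutes with pull-back along groupoid morphisms.
Hence the dual depends only on $(\XX\to\YY,b)$, and it commutes with base change along any continuous map to $\YY$.

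\begin{rmk}
If $b$ is trivial, then $\hX$ is the covering associated with the band through the action of $\Out(G)$ on $\Irr(G)$.
The pair $(\hX,c)$ is then the dual of \cite{HHPSA, TT1}, up to the choice between $c$ and $c\inv$.
This choice is immaterial, since passing to contragredient representations exchanges the two.
\end{rmk}

\subsection{State spaces}

We call a morphism $\ZZ\to\YY$ \textbf{proper \'etale} if, locally on $\YY$, it is a projection whose fiber is a finite groupoid.
Both $\XX\to\YY$ and $\hX\to\YY$ are of this kind.
Let $b$ be a $B$-field on $\ZZ$ and $y$ a loop of $\YY$.
The loops of $\ZZ$ over $y$ form a finite groupoid.
We let $\cA_y(\ZZ,b)$ be the space of sections of their lines which are invariant under isomorphisms.

For orbifolds, the map $I\ZZ\to I\YY$ is again proper \'etale, and $\cA(\ZZ,b)$ is the local system obtained by pushing $L_b$ forward.
A finite groupoid has no higher cohomology with complex coefficients, so
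\begin{equation}\label{eq:leray}
\cH(\ZZ,b)=H^\bullet\big(I\YY,\cA(\ZZ,b)\big).
\end{equation}

We return to the gerbe $\XX$.
For a loop $y\in Y_1$ at $m$, let
\[ Z_y=\{a\in A_y \mid aa'=a'a \text{ for all } a'\in A_m\}. \]

\begin{prop}\label{prop:center}
\begin{enumerate}
\item We have $\cA_y(\XX,b)=Z_y=\bigoplus_\rho e_\rho Z_y$.
\item If $y\rho\neq\rho$, then $e_\rho Z_y=0$.
If $y\rho=\rho$, then $e_\rho Z_y$ is a line.
Any generator $u$ of this line has an inverse $u\inv\in e_\rho Z_{y\inv}$ with respect to the unit $e_\rho$, and $e_\rho A_y=\End(V_\rho)\,u$.
\item When $y\rho=\rho$, the map $u\mapsto(v\mapsto u\otimes v)$ identifies $e_\rho Z_y$ with $\widehat\ell_{(y,\rho)}$.
These identifications respect products and conjugation.
\end{enumerate}
Hence there is a canonical isomorphism $\Phi:\cA_y(\XX,b)\to\cA_y(\hX,c)$, namely $a\mapsto(e_\rho a)_\rho$.
\end{prop}

\begin{proof}
(1) A section of the lines over $\phi\inv(y)$ is an element of $A_y$.
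It is invariant under conjugation by the kernel of $\phi$ exactly when it commutes with $A_m$.

(2) We have $e_\rho Z_y\subset e_\rho A_ye_\rho$, which vanishes if $y\rho\ne\rho$.
Suppose $y\rho=\rho$, and take a non zero $\xi\in\ell_x\subset A_y$.
Conjugation by $\xi$ is an automorphism of $e_\rho A_m=\End(V_\rho)$, so it is conjugation by some invertible $P\in\End(V_\rho)$.
The element $u=P\inv\xi$ commutes with $A_m$, is invertible, and satisfies $e_\rho A_y=\End(V_\rho)u$.
Therefore $e_\rho Z_y=\C u$.

(3) The map $v\mapsto u\otimes v$ is $A_m$-linear and non zero.
The product of the maps attached to $u$ and $u'$ is $v\mapsto uu'\otimes v$.
For conjugation, take an arrow $y'$ with $\bt(y')=m$ and a non zero $\xi\in\ell_{x'}$ with $\phi(x')=y'$.
A generator of $\widehat\ell_{(y',\rho)}$ has the form $u':v\mapsto\xi\otimes Tv$, with $T$ linear.
Both $u'\cdot u$ and $(\xi u\xi\inv)\cdot u'$ equal $v\mapsto\xi u\otimes Tv$, as required.
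\end{proof}

\begin{cor}\label{cor:state}
Let $\YY$ be a compact complex orbifold.
Then $\Phi$ induces an isomorphism
\[ \Phi=(\Phi_k):\cH(\XX,b)\longrightarrow\bigoplus_k\cH(\hX_k,c), \]
which preserves the unit and the grading and satisfies
\[ (\alpha,\alpha')=\sum_k\Big(\frac{d_k}{|G|}\Big)^2(\Phi_k\alpha,\Phi_k\alpha'). \]
\end{cor}

\begin{proof}
By Proposition~\ref{prop:center}, $\Phi$ is an isomorphism of local systems on $I\YY$, so we may apply Eq.~\eqref{eq:leray}.
The unit is preserved because $1=\sum_\rho e_\rho$.
The grading is preserved because the age of a loop depends only on its image in $I\YY$.
Finally, integration along the fiber of $I\XX\to I\YY$ pairs $a\in Z_y$ with $a'\in Z_{y\inv}$ to give $\varepsilon(aa')/|G|$.
By Lemma~\ref{lem:algebra}(1), this is the sum over $\rho$ of $(d_\rho/|G|)^2$ times the scalar $(e_\rho a)(e_\rho a')$.
\end{proof}

\section{Holonomy along surfaces}

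In this section, $\Sigma$ is a closed connected oriented surface of genus $g$ from which $n\geq0$ open discs have been removed.
The boundary circles $\partial_1,\dots,\partial_n$ are oriented as the boundaries of these discs.

\subsection{Holonomy of a $B$-field}

We first recall the holonomy of a flat abelian gerbe \cite{Brylinski, PRY}.
Let $b$ be a $B$-field on a stack $\ZZ$.
A closed path $\lambda:S^1\to\ZZ$ is a cyclic sequence of paths in the unit space joined by arrows $x_1,\dots,x_j$.
We set $\ell(\lambda)=\ell_{x_1}\otimes\dots\otimes\ell_{x_j}$.
As $\ell$ is flat and multiplicative, this line does not depend on the decomposition.
Homotopies induce isomorphisms of lines, and the lines of based paths multiply under concatenation.
In particular, a disc bounding $\lambda$ singles out a non zero vector of $\ell(\lambda)$.
A loop $x$ of the groupoid defines a closed path whose line is $\ell_x$.

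Choose a base point in $\Sigma$ and a standard system of based closed paths
$\gamma_1,\delta_1,\dots,\gamma_g,\delta_g,\nu_1,\dots,\nu_n$, where $\nu_i$ runs out to $\partial_i$, around it, and back.
Cutting $\Sigma$ along them leaves a disc with boundary
\[ w=[\gamma_1,\delta_1]\cdots[\gamma_g,\delta_g]\,\nu_1\cdots\nu_n . \]
Given $s:\Sigma\to\ZZ$, let $\zeta\in\ell(s\circ w)$ be the vector singled out by this disc.

\begin{defn}
The \textbf{holonomy} of $b$ along $s$ is the linear form $\Hol_b(s)$ on $\bigotimes_i\ell(s|_{\partial_i})$ defined by
\begin{equation}\label{eq:hol}
[\xi_1,\eta_1]\cdots[\xi_g,\eta_g]\;\omega_1\cdots\omega_n=\Hol_b(s)(\omega_1,\dots,\omega_n)\;\zeta .
\end{equation}
Here $\xi_j\in\ell(s\circ\gamma_j)$ and $\eta_j\in\ell(s\circ\delta_j)$ are any non zero vectors, and $\omega_i\in\ell(s\circ\nu_i)=\ell(s|_{\partial_i})$.
\end{defn}

Non zero vectors $\omega_i$ trivialize $s^*b$ along the boundary and so define a class in $H^2(\Sigma,\partial\Sigma;\C^\times)$.
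Eq.~\eqref{eq:hol} evaluates this class on the fundamental cycle, with a fixed sign convention.
Hence the holonomy is independent of the system of paths and invariant under homotopy.

\subsection{Lifts of a surface}

Let $\ZZ\to\YY$ be proper \'etale, let $b$ be a $B$-field on $\ZZ$, and let $f:\Sigma\to\YY$ be continuous.
The lifts of $f$ to $\ZZ$ form a groupoid $\Lift(f,\ZZ)$, which is equivalent to a finite one.
For a closed path $\lambda$ in $\YY$, let $\cA_\lambda(\ZZ,b)$ be the space of invariant sections of the lines $\ell(\tilde\lambda)$, where $\tilde\lambda$ runs over the lifts of $\lambda$.
When $\lambda$ comes from a loop $y$ of the groupoid, this is the space $\cA_y(\ZZ,b)$ introduced above.

\begin{defn}
For $a_i\in\cA_{f|\partial_i}(\ZZ,b)$, the \textbf{weighted number of lifts} of $f$ is
\[ \cW_f^{\ZZ,b}(a_1,\dots,a_n)=\sum_{s}\frac{1}{|\Aut(s)|}\,
\Hol_b(s)\big(a_1(s|_{\partial_1}),\dots,a_n(s|_{\partial_n})\big), \]
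where $s$ runs over the isomorphism classes in $\Lift(f,\ZZ)$.
\end{defn}

Now let $\XX\to\YY$ be a $G$-gerbe with $B$-field $b$.
All the data are locally constant.
Their pull-back to a connected graph with fundamental group $\Pi$ is therefore given by an extension of groups
\begin{equation}\label{eq:ext}
1\to G\to E\xrightarrow{\ \phi\ }\Pi\to1
\end{equation}
and multiplicative lines $\ell_x$, $x\in E$.
This is a $G$-extension over a point, so Section 2 applies to it.
It yields spaces $A_y\supset Z_y$ for $y\in\Pi$, and an action of $\Pi$ on $\Irr(A_1)$ which describes the pull-back of $\hX$.
Taking the graph to be a circle, we obtain $\Phi:\cA_\lambda(\XX,b)\to\cA_\lambda(\hX,c)$ for every closed path $\lambda$.
By naturality it agrees with the previous $\Phi$ on loops of the groupoid.

The next lemma computes the contribution of a handle.
For each $x\in E$, choose a non zero $\xi_x\in\ell_x$.

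\begin{lem}\label{lem:handle}
Given $\gamma,\delta\in\Pi$, the element
\[ K(\gamma,\delta)=\sum_{\phi(x)=\gamma,\ \phi(x')=\delta}\xi_x\,\xi_{x'}\,\xi_x\inv\,\xi_{x'}\inv \]
commutes with $A_1$.
We have $e_\rho K(\gamma,\delta)=0$ unless both $\gamma$ and $\delta$ fix $\rho$.
If they do, then
\[ e_\rho K(\gamma,\delta)=\Big(\frac{|G|}{d_\rho}\Big)^2[u_\gamma,u_\delta] \]
for any generators $u_\gamma\in e_\rho Z_\gamma$ and $u_\delta\in e_\rho Z_\delta$.
\end{lem}

\begin{proof}
The tensor $\xi_x\otimes\xi_x\inv$ does not depend on the choice of $\xi_x$.
Translating $x$ by $G$ on the left and on the right, we find, for $a\in A_1$,
\begin{align*}
\sum_{\phi(x)=\gamma} a\xi_x\otimes\xi_x\inv&=\sum_{\phi(x)=\gamma}\xi_x\otimes\xi_x\inv a,\\
\sum_{\phi(x)=\gamma}\xi_xa\otimes\xi_x\inv&=\sum_{\phi(x)=\gamma}\xi_x\otimes a\xi_x\inv,
\end{align*}
and likewise for $\delta$.
Number the five gaps in the word $\xi_x\xi_{x'}\xi_x\inv\xi_{x'}\inv$ from $0$ to $4$.
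Under the sum, these identities move an element $a$ from gap $0$ to gap $3$, then to $2$, to $1$ and to $4$.
So $K(\gamma,\delta)$ commutes with $A_1$.

The same moves show that $e_\rho K(\gamma,\delta)$ is unchanged when $e_\rho$ is inserted into every gap.
By Lemma~\ref{lem:algebra}(2), it vanishes unless $\gamma\rho=\delta\rho=\rho$.
In that case, write $e_\rho\xi_x=P_xu_\gamma$ and $e_\rho\xi_{x'}=P_{x'}u_\delta$, with $P_x,P_{x'}\in\End(V_\rho)$.
Since $u_\gamma$ and $u_\delta$ commute with $\End(V_\rho)$,
\[ e_\rho K(\gamma,\delta)=\Big(\sum_{x,x'}P_xP_{x'}P_x\inv P_{x'}\inv\Big)[u_\gamma,u_\delta]. \]
For $T\in\End(V_\rho)$, the operator $\sum_xP_xTP_x\inv$ commutes with $A_1$.
By Schur's lemma it equals $\frac{|G|}{d_\rho}\Tr(T)$.
In matrix entries,
\[ \sum_x(P_x)_{ij}(P_x\inv)_{kl}=\frac{|G|}{d_\rho}\,\delta_{il}\delta_{jk}. \]
The same holds for the $P_{x'}$, and it gives $\sum_{x'}\Tr(P_{x'})P_{x'}\inv=|G|/d_\rho$.
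Summing first over $x$ and then over $x'$, we obtain $(|G|/d_\rho)^2$.
\end{proof}

\subsection{The surface formula}

\begin{thm}\label{thm:surface}
Let $\XX\to\YY$ be a $G$-gerbe with $B$-field $b$ and dual $(\hX,c)$.
For every continuous map $f:\Sigma\to\YY$ and all $a_i\in\cA_{f|\partial_i}(\XX,b)$,
\[ \cW_f^{\XX,b}(a_1,\dots,a_n)=\sum_k\Big(\frac{d_k}{|G|}\Big)^{2-2g}\,\cW_f^{\hX_k,c}(\Phi_ka_1,\dots,\Phi_ka_n). \]
\end{thm}

\begin{proof}
Up to homotopy, $\Sigma$ is obtained from the wedge of the circles $\gamma_j,\delta_j,\nu_i$ by attaching a disc $D$ along $w$.
Let $\Pi$ be the free group on these circles and consider the extension \eqref{eq:ext}.
Then $a_i\in Z_{\nu_i}$.

Over $D$, the pair $(\XX,b)$ is the product of $D$ with its fiber at the base point.
Following the constant section of this product around $\partial D$ gives an element $x_0\in E$ over $w$ and a non zero vector $\zeta\in\ell_{x_0}$.
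Because the structure over $D$ is a product, $\zeta$ commutes with $A_1$.
In particular, $w$ acts trivially on $\Irr(A_1)$.

\emph{Lifts to $\XX$.}
A lift over the wedge is a splitting of \eqref{eq:ext}, that is, a choice of elements $x_j,x_j',x_i''\in E$ over $\gamma_j,\delta_j,\nu_i$.
Isomorphisms of lifts are conjugations by $G$.
The lift extends over $D$ if and only if
\[ [x_1,x_1']\cdots[x_g,x_g']\,x_1''\cdots x_n''=x_0 . \]
The extension is then unique.
It is isomorphic over $D$ to the constant section, so the vector singled out by the disc is $\zeta$.
Summing Eq.~\eqref{eq:hol} over all these splittings and dividing by $|G|$, we get
\begin{equation}\label{eq:count}
\cW_f^{\XX,b}(a_1,\dots,a_n)=\frac{\varepsilon(N)}{|G|},\qquad
N=K(\gamma_1,\delta_1)\cdots K(\gamma_g,\delta_g)\,a_1\cdots a_n\,\zeta\inv\in A_1 .
\end{equation}
Indeed, $\varepsilon$ retains exactly the terms in which the relation above holds.

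\emph{Lifts to $\hX$.}
A lift of $f$ to the covering $\hX$ is a class $\rho\in\Irr(A_1)$ fixed by $\Pi$, and it has no automorphisms.
By Proposition~\ref{prop:center}(3), the line of $c$ over $y\in\Pi$ is $e_\rho Z_y$.
Over $D$, the constant module $V_\rho$ trivializes $c$, so the vector singled out by the disc is $v\mapsto\zeta\otimes v$, that is, $e_\rho\zeta$.
The contribution of this lift to $\cW_f^{\hX,c}(\Phi a_1,\dots,\Phi a_n)$ is thus the number $h_\rho$ defined by
\[ [u_{\gamma_1},u_{\delta_1}]\cdots[u_{\gamma_g},u_{\delta_g}]\,(e_\rho a_1)\cdots(e_\rho a_n)=h_\rho\,e_\rho\zeta . \]

\emph{Comparison.}
Every factor of $N$ commutes with $A_1$, so we may multiply each of them by $e_\rho$.
By Lemma~\ref{lem:handle} and Proposition~\ref{prop:center}(2), we have $e_\rho N=0$ unless all the generators of $\Pi$ fix $\rho$.
If they do, then $e_\rho N=(|G|/d_\rho)^{2g}h_\rho e_\rho$.
Lemma~\ref{lem:algebra}(1) now turns Eq.~\eqref{eq:count} into
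\[ \cW_f^{\XX,b}(a_1,\dots,a_n)=\sum_{\rho\text{ fixed by }\Pi}\Big(\frac{d_\rho}{|G|}\Big)^{2-2g}h_\rho , \]
which is the required formula.
\end{proof}

\section{Stable maps and proper \'etale morphisms}

From now on, a \textbf{target} is a smooth proper Deligne--Mumford stack over $\C$ with projective coarse space.
$B$-fields and cohomology refer to the underlying complex orbifold.
If $\YY$ is a target and $\ZZ\to\YY$ is proper \'etale, then $\ZZ$ is a target: it is algebraic by the Riemann existence theorem, and its coarse space is finite over that of $\YY$.
We fix $g$ and $n$.

\subsection{Twisted curves}\label{sec:curves}

A twisted curve \cite{AV} is a connected proper nodal orbifold curve with $n$ markings, which has non trivial isotropy only at the markings and the nodes.
Its local model at a marking is $[\C/\mu_r]$.
At a node it is $[\{z_1z_2=0\}/\mu_r]$, with weights $(1,-1)$.
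The integer $r$ is the \textbf{index} of the point.
Let $\TT$ be the stack of twisted curves of genus $g$ together with a section of each of the $n$ marking gerbes.

We use the following description, due to Olsson \cite{Olsson}.
The stack $\TT$ is algebraic and smooth.
Over a versal deformation of a prestable curve, choosing a twisted structure of index $r_e$ at the node $e$ amounts to choosing an $r_e$-th root of the smooth divisor along which this node persists.
Choosing a section of a marking of index $r_i$ amounts to choosing an $r_i$-th root of the tangent line at the marked point.

Let $\TT'$ be the stack of pairs $(C',m)$, where $C'\in\TT$ and $m$ is a locally constant function on the nodes and markings of $C'$ which divides the index.
Dividing out the subgroups $\mu_m$ of the isotropy groups gives a twisted curve $C$ and a morphism $C'\to C$, which is $z\mapsto z^m$ in local coordinates.
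We obtain two maps
\[ \sigma,\tau:\TT'\to\TT,\qquad \sigma(C',m)=C',\quad \tau(C',m)=C . \]

\begin{lem}\label{lem:roots}
The map $\sigma$ is \'etale and $\tau$ is flat.
The fiber of $\tau$ over a curve $C$ is the disjoint union, over all families $m=(m_e,m_i)$ of positive integers indexed by the nodes and markings, of the stacks
\[ \prod_e\big[\Spec\big(\C[t]/(t^{m_e})\big)/\mu_{m_e}\big]\times\prod_iB\mu_{m_i}. \]
Each of them has a single point $C_m$ and has degree $1/(m_1\cdots m_n)$.
\end{lem}

Here the degree of $[\Spec R/\Gamma]$, with $R$ Artinian and $\Gamma$ finite, is $\dim_\C R/|\Gamma|$.

\begin{proof}
The function $m$ extends uniquely over deformations of $C'$, so $\sigma$ is \'etale.
In Olsson's description, $\tau$ sends an $rm$-th root to its $m$-th power.
So, near $C$ and for given $m$, it is the stack of $m_e$-th roots of the divisors of the nodes and of $m_i$-th roots of the line bundles at the markings.
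Such a stack is flat and has the stated fiber.
\end{proof}

To a twisted curve $C$ we attach a surface $\Sigma$ as in Section 3 and a continuous map $\kappa:\Sigma\to C$, which is an isomorphism away from the nodes and markings.
At a marking we use polar coordinates, $([0,\infty)\times S^1)/\mu_r\to[\C/\mu_r]$.
At a node we use $(\R\times S^1)/\mu_r$, and we send $(t,u)$ to $(tu,0)$ for $t\geq0$ and to $(0,|t|u\inv)$ for $t\leq0$.
In both cases $\mu_r$ acts freely on $S^1$.
The circle $\partial_i$ is mapped into the $i$-th marking and represents the canonical generator of $\mu_{r_i}$.

These formulas are compatible with $z\mapsto z^m$.
Thus all the curves $C_m$ have the same surface $\Sigma$, and $\kappa$ factors through the corresponding maps $\kappa_m:\Sigma\to C_m$.

\subsection{Gromov--Witten classes with a $B$-field}

Let $\ZZ$ be a target and $\beta$ a curve class of its coarse space.
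A \textbf{stable map} to $\ZZ$ is a representable morphism $f:C\to\ZZ$, with $C\in\TT$, whose induced map of coarse spaces is stable.
By \cite{AV, AGV}, the stable maps of class $\beta$ form a proper Deligne--Mumford stack $\MM(\ZZ)$, with evaluation maps $\ev_i:\MM(\ZZ)\to I\ZZ$.
It has a virtual class $[\MM(\ZZ)]^{\vir}$, defined by the perfect obstruction theory $(R\pi_*f^*T_\ZZ)^\vee$ relative to $\TT$, where $\pi$ is the universal curve.
As usual, we compensate for the sections of the markings by setting
\[ [\MM(\ZZ)]^{\wt}=r_1\cdots r_n\,[\MM(\ZZ)]^{\vir}. \]

Let $b$ be a $B$-field on $\ZZ$.
For a stable map $f$, the line of the closed path $f\circ\kappa|_{\partial_i}$ is the fiber of $L_b$ at $\ev_i(f)$.
There is no ambiguity in this identification, since a central extension of the cyclic group $\mu_{r_i}$ is abelian.

\begin{lem}
The forms $\Hol_b(f\circ\kappa)$ do not depend on the local coordinates used to define $\kappa$.
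They define a morphism of local systems $\Hol_b:\bigotimes_i\ev_i^*L_b\to\C$ on $\MM(\ZZ)$.
\end{lem}

\begin{proof}
Let $S$ be a versal deformation of $C$, with equations $z_1z_2=t_e$ at the nodes.
Form $\tilde S\to S$ by replacing each $t_e$ with its polar coordinates.
Do the same to $z_1$ and $z_2$, and to the coordinates at the markings.
The result is a bundle of surfaces over $\tilde S$, with fiber coordinates $|z_1|-|z_2|$ and $\arg z_1$ near a node, which maps to the universal curve.
Its fibers are the maps $\kappa$ of the curves of the family.
A change of local coordinates on a nodal curve only moves the point of $\tilde S$ within its fiber, up to homotopy.

Any family of stable maps is locally pulled back from $S$ as a family of curves.
By homotopy invariance, the holonomy is locally constant on the pull-back of $\tilde S$.
The map $\tilde S\to S$ is proper with connected fibers, so the holonomy descends to a locally constant form on the base of the family.
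\end{proof}

The following definition is that of Pan--Ruan--Yin \cite{PRY}.
For trivial $b$ it is the usual one \cite{CR, AGV}.

\begin{defn}
The \textbf{Gromov--Witten class} of $\alpha_1,\dots,\alpha_n\in\cH(\ZZ,b)$ is
\[ \GW^{\ZZ,b}(\alpha_1,\dots,\alpha_n)=\Hol_b\big(\ev_1^*\alpha_1\cup\dots\cup\ev_n^*\alpha_n\big)\cap[\MM(\ZZ)]^{\wt}\in H_\bullet(\MM(\ZZ);\C). \]
The invariant $\langle\alpha_1\psi^{j_1},\dots,\alpha_n\psi^{j_n}\rangle^{\ZZ,b}_{g,\beta}$ is the integral of $\psi_1^{j_1}\cdots\psi_n^{j_n}$ over this class, where $\psi_i$ is the cotangent class of the coarse curve at the $i$-th marking.
\end{defn}

\subsection{Virtual classes}

In the rest of this section, $p:\ZZ\to\YY$ is a proper \'etale morphism of targets and $\beta$ is a curve class of $\YY$.
We let $\MM(\ZZ)$ be the union of the moduli stacks of all the classes of $\ZZ$ lying over $\beta$, and we interpret the invariants accordingly.
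This union is finite, because an ample class pulls back to an ample class.

Let $f':C'\to\ZZ$ be a family of stable maps.
At each node and marking, let $m$ be the order of the kernel of the homomorphism induced by $p\circ f'$ on isotropy groups.
The inertia of $\YY$ is finite and unramified, so $m$ is locally constant.
The map $p\circ f'$ factors uniquely through a representable map $f$ from $C=\tau(C',m)$, which is its relative coarse space \cite{AV, AOV}.
Since $p$ is finite on coarse spaces, $f$ is stable if and only if $f'$ is.
This defines $q:\MM(\ZZ)\to\MM(\YY)$ and
\[ j:\MM(\ZZ)\longrightarrow\MM(\YY)\times_{\TT,\tau}\TT' . \]

\begin{prop}\label{prop:virtual}
\begin{enumerate}
\item The map $j$ is \'etale. Its fiber over $(f,C_m)$ is the groupoid of representable lifts to $\ZZ$ of the composite $C_m\to C\xrightarrow{f}\YY$.
\item The map $q$ is proper and flat, with zero dimensional fibers, and
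\[ q^*[\MM(\YY)]^{\vir}=[\MM(\ZZ)]^{\vir}. \]
\end{enumerate}
\end{prop}

\begin{proof}
(1) Take a family $(f,C',m)$ in the target of $j$ and a representable lift $f'$ of $C'\to\YY$.
As $f$ is representable, the function attached to $f'$ above is the given $m$.
This identifies the fibers of $j$.
Since $p$ is \'etale, a lift extends uniquely over any nilpotent thickening of the base, and it remains representable.
So $j$ is formally \'etale.
It is locally of finite presentation, hence \'etale.

(2) Both moduli stacks are proper, so $q$ is proper.
By (1) and Lemma~\ref{lem:roots}, it is flat with zero dimensional fibers.

Virtual classes commute with flat base change of the smooth base \cite[Proposition 7.2]{BF}.
Thus the pull-back of $[\MM(\YY)]^{\vir}$ to $\MM(\YY)\times_\TT\TT'$ is the virtual class of the pulled back obstruction theory, relative to $\TT'$.
The maps $j$ and $\sigma$ are \'etale, so they do not change the relative intrinsic normal cone.
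It remains to compare the two obstruction theories on $\MM(\ZZ)$.

Let $\varpi:C'\to C$ be the universal map between the two families of curves $\pi'$ and $\pi$.
Locally $\varpi_*$ takes invariants under a finite group, so $R\varpi_*\mathcal O_{C'}=\mathcal O_C$.
Together with $T_\ZZ=p^*T_\YY$, this gives
\[ R\pi'_*f'^*T_\ZZ=R\pi'_*\varpi^*f^*T_\YY=R\pi_*f^*T_\YY . \]
The maps to the cotangent complex are induced by the differentials of $f$ and $f'$.
They correspond under this identification because $p\circ f'=f\circ\varpi$.
\end{proof}

\subsection{Push-forward of Gromov--Witten classes}

The next lemma shows that the twisted curves $C_m$, taken all together, behave like the single smooth surface $\Sigma$.

\begin{lem}\label{lem:lifts}
Let $f:C\to\YY$ be a stable map.
Composition with the maps $\kappa_m$ is an equivalence of groupoids
\[ \coprod_m\big\{\text{representable lifts of }C_m\to\YY\text{ to }\ZZ\big\}\longrightarrow\Lift(f\circ\kappa,\ZZ). \]
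\end{lem}

\begin{proof}
A continuous lift is a section of the proper \'etale morphism $C_m\times_\YY\ZZ\to C_m$.
Such a section is a finite covering of its image, so it is algebraic by the Riemann existence theorem.
We may therefore work topologically.

Both sides are the global sections of stacks on the coarse curve, and we compare these stacks locally.
Away from the nodes and markings there is nothing to prove.
Consider a node or marking of index $r$.
A small neighborhood of it in $C$ retracts onto $B\mu_r$.
Its preimages in $C_m$ and $\Sigma$ retract onto $B\mu_{rm}$ and onto a circle.
The maps between the three are given by $\Z\to\Z/rm\to\Z/r$.

Let $y$ be the image in $\YY$ of the generator of $\Z/r$.
It has order $r$, since $f$ is representable.
A lift over the circle is a loop $x$ of $\ZZ$ lying over $y$.
A representable lift over $B\mu_{rm}$ is such a loop of order exactly $rm$.
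In both cases the isomorphisms are the conjugations lying over the identity of $\YY$.
Every $x$ over $y$ has order $rm$ for exactly one $m$, and the lemma follows.
\end{proof}

We also need a projection formula with coefficients.
Let $q:\MM'\to\MM$ be a flat morphism of proper Deligne--Mumford stacks, with zero dimensional fibers.
Let $\cF$ be a local system on $\MM$, and let $\varphi:q^*\cF\to\C$ be a morphism of local systems.
At a point $f$ of $\MM$, set
\[ (\tr\varphi)_f=\sum_{N}\deg(N)\,\varphi_N\ :\ \cF_f\to\C . \]
Here $N$ runs over the connected components of the fiber $\MM'\times_\MM\Spec\C$, and $\varphi_N$ is the value of $\varphi$ at the point of $N$.

\begin{lem}\label{lem:trace}
The forms $(\tr\varphi)_f$ define a morphism of local systems $\cF\to\C$.
For $\alpha\in H^\bullet(\MM,\cF)$ and any algebraic cycle class $v$ on $\MM$,
\[ q_*\big(\varphi(q^*\alpha)\cap q^*v\big)=(\tr\varphi)(\alpha)\cap v\quad\text{in }H_\bullet(\MM;\C). \]
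\end{lem}

\begin{proof}
Take a small chart around $f$ on which $\cF$ is constant.
By properness, the components of its preimage correspond to the components $N$ of the fiber.
On each of them $\varphi$ is constant, and by flatness so is the degree of the fibers.
This proves the first assertion.

For the second, pair both sides with a cohomology class of $\MM$ and absorb that class into $\alpha$.
We are left with an equality of numbers, in which we may take $v$ to be the class of an irreducible closed substack.
This substack receives a generically finite surjection from a smooth projective variety.
Flat pull-back and $\tr\varphi$ are compatible with base change to this variety.
So we may assume that $\MM$ is a smooth projective variety and $v=[\MM]$.

Represent $\alpha$ by a top degree form with values in $\cF$.
The left side is the integral of $\varphi(q^*\alpha)$ over the components of $\MM'$, counted with multiplicities.
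It can be computed over a dense open subset of $\MM$ above which the reduced components are disjoint and \'etale.
There, summing along the fibers gives the form $(\tr\varphi)(\alpha)$.
\end{proof}

Let $b$ be a $B$-field on $\ZZ$, and write $\cA=\cA(\ZZ,b)$.
Using Eq.~\eqref{eq:leray}, we regard a class $\alpha\in\cH(\ZZ,b)$ as an element of $H^\bullet(I\YY,\cA)$.

\begin{thm}\label{thm:push}
The weighted numbers of lifts $\cW^{\ZZ,b}_{f\circ\kappa}$ define a morphism of local systems
$\cW^{\ZZ,b}:\bigotimes_i\ev_i^*\cA\to\C$ on $\MM(\YY)$, and
\[ q_*\GW^{\ZZ,b}(\alpha_1,\dots,\alpha_n)=\cW^{\ZZ,b}\big(\ev_1^*\alpha_1\cup\dots\cup\ev_n^*\alpha_n\big)\cap[\MM(\YY)]^{\wt}. \]
\end{thm}

\begin{proof}
Let $\cF=\bigotimes_i\ev_i^*\cA$, and let $\alpha=\ev_1^*\alpha_1\cup\dots\cup\ev_n^*\alpha_n\in H^\bullet(\MM(\YY),\cF)$.
At a point $f'$ of $\MM(\ZZ)$ with indices $r_i'$ at the markings, set
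\[ \varphi(a_1\otimes\dots\otimes a_n)=r_1'\cdots r_n'\;\Hol_b(f')\big(a_1(\ev_1f'),\dots,a_n(\ev_nf')\big). \]
This is a morphism $q^*\cF\to\C$.
By Proposition~\ref{prop:virtual}(2), the Gromov--Witten class is $\varphi(q^*\alpha)\cap q^*[\MM(\YY)]^{\vir}$.
In view of Lemma~\ref{lem:trace}, it suffices to show that
\[ (\tr\varphi)_f=r_1\cdots r_n\,\cW^{\ZZ,b}_{f\circ\kappa} \]
for every stable map $f:C\to\YY$, where the $r_i$ are the indices of the markings of $C$.

By Proposition~\ref{prop:virtual}(1), the fiber of $q$ over $f$ is \'etale over the fiber of $\tau$ over $C$.
Above the point $C_m$ lies the groupoid of representable lifts of $C_m\to\YY$.
Degrees multiply, so Lemma~\ref{lem:roots} gives
\[ (\tr\varphi)_f=\sum_m\frac{1}{m_1\cdots m_n}\sum_{f':C_m\to\ZZ}\frac{\varphi_{f'}}{|\Aut(f')|}. \]
The inner sum runs over isomorphism classes of representable lifts from the fixed curve $C_m$, and $\Aut(f')$ is the automorphism group of $f'$ as a lift.
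On $C_m$ we have $r_i'=r_im_i$, so the factors $m_i$ cancel.
By definition $\Hol_b(f')=\Hol_b(f'\circ\kappa_m)$.
By Lemma~\ref{lem:lifts}, the double sum is then $r_1\cdots r_n$ times the sum over $\Lift(f\circ\kappa,\ZZ)$ which defines $\cW^{\ZZ,b}_{f\circ\kappa}$.
\end{proof}

\section{The duality theorem}

\subsection{$G$-gerbes over stacks}

We can now prove the main result of the paper.

\begin{thm}\label{thm:main}
Let $\YY$ be a smooth proper Deligne--Mumford stack over $\C$ with projective coarse space.
Let $G$ be a finite group, $\XX\to\YY$ a $G$-gerbe with arbitrary band, and $b$ a $B$-field on $\XX$.
Let $(\hX,c)$ be the dual, and let $q:\MM(\XX)\to\MM(\YY)$ and $q_k:\MM(\hX_k)\to\MM(\YY)$ be the natural maps.
Then, for all $g$, $n$, $\beta$ and all $\alpha_1,\dots,\alpha_n\in\cH(\XX,b)$,
\[ q_*\GW^{\XX,b}(\alpha_1,\dots,\alpha_n)=\sum_k\Big(\frac{d_k}{|G|}\Big)^{2-2g}\,q_{k*}\GW^{\hX_k,c}(\Phi_k\alpha_1,\dots,\Phi_k\alpha_n) \]
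in $H_\bullet(\MM(\YY);\C)$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:push} to $\XX\to\YY$ and to each $\hX_k\to\YY$.
Identify $\cA(\XX,b)$ with $\bigoplus_k\cA(\hX_k,c)$ by means of $\Phi$.
The two sides are then obtained from the same class $\ev_1^*\alpha_1\cup\dots\cup\ev_n^*\alpha_n$ by applying, respectively, the morphisms of local systems
\[ \cW^{\XX,b}\qquad\text{and}\qquad\sum_k\Big(\frac{d_k}{|G|}\Big)^{2-2g}\cW^{\hX_k,c}\circ\Phi_k^{\otimes n}, \]
and capping with $[\MM(\YY)]^{\wt}$.
These two morphisms agree at every point $f$, by Theorem~\ref{thm:surface} applied to $f\circ\kappa$.
\end{proof}

Let $F_g$ denote the genus $g$ descendant potential, that is, the generating series of the invariants, with the Novikov variables of $\YY$.

\begin{cor}\label{cor:potential}
\begin{enumerate}
\item Eq.~\eqref{eq:intro} holds. Equivalently,
\[ \sum_g\hbar^{g-1}F_g^{\XX,b}(\mathbf t)=\sum_k\sum_g\Big(\frac{\hbar\,|G|^2}{d_k^2}\Big)^{g-1}F_g^{\hX_k,c}(\Phi_k\mathbf t). \]
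\item The map $\Phi$ is an isomorphism from the big quantum cohomology ring of $(\XX,b)$ onto the product of those of the $(\hX_k,c)$.
\end{enumerate}
\end{cor}

\begin{proof}
The maps $q$ and $q_k$ do not change the coarse curve, so the classes $\psi_i$ are pulled back from $\MM(\YY)$.
This gives (1).
The quantum product is determined by the pairing and the genus zero invariants.
By Corollary~\ref{cor:state} and (1), both are multiplied by the same factor $(d_k/|G|)^2$ on the $k$-th summand.
This gives (2).
\end{proof}

Any other class pulled back from $\MM(\YY)$ may be inserted in the same way.
This applies to Hodge classes, to ancestor classes, and to characteristic classes of $R\pi_*f^*E$ for a vector bundle $E$ on $\YY$.

\begin{cor}
The Gromov--Witten theory of any target, with any $B$-field, is a direct sum of Gromov--Witten theories of effective orbifolds with $B$-fields, up to a rescaling of $\hbar$ on each summand.
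\end{cor}

\begin{proof}
A connected target is a gerbe over an effective one, whose structure group is the generic isotropy group.
A finite covering of an effective orbifold is effective.
\end{proof}

\subsection{$G$-gerbes over manifolds}

Let $N$ be a smooth projective variety, and take $b$ to be trivial.
Over a good open covering of $N$, a $G$-gerbe is given by a non abelian 2-cocycle $(\lambda_{ij},g_{ijk})$, with values in $\Aut(G)$ and in $G$ \cite[Section 3]{LSX}.
It arises from arrows $\xi_{ij}$ such that $\xi_{ij}\xi_{jk}=\xi_{ik}g_{ijk}$, and $\lambda_{ij}$ is conjugation by $\xi_{ij}$.

The dual is the finite \'etale covering $\widehat N\to N$ with fiber $\Irr(G)$, glued by the $\lambda_{ij}$.
On matching sheets, with representations $\rho_i$, choose invertible intertwiners $T_{ij}$ such that $T_{ij}\rho_j(h)=\rho_i(\lambda_{ij}h)T_{ij}$ for $h\in G$.
The maps $v\mapsto\xi_{ij}\otimes T_{ij}\inv v$ are bases of the lines $\widehat\ell$.
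In these bases, $c$ is the scalar cocycle defined by
\begin{equation}\label{eq:cocycle}
T_{ik}\,\rho_k(g_{ijk})=c_{ijk}\,T_{ij}T_{jk}.
\end{equation}
Since $\widehat N$ is a manifold, the holonomy of $c$ along a stable map depends only on its class $\widehat\beta\in H_2(\widehat N;\Z)$.
We denote it by $c(\widehat\beta)$.

\begin{cor}
For every $G$-gerbe $\XX$ over a smooth projective variety $N$,
\[ \big\langle\alpha_1\psi^{j_1},\dots,\alpha_n\psi^{j_n}\big\rangle^{\XX}_{g,\beta}
=\sum_k\sum_{\widehat\beta\mapsto\beta}\Big(\frac{d_k}{|G|}\Big)^{2-2g}c(\widehat\beta)\,
\big\langle\Phi_k(\alpha_1)\psi^{j_1},\dots,\Phi_k(\alpha_n)\psi^{j_n}\big\rangle^{\widehat N_k}_{g,\widehat\beta}, \]
where the right hand side involves the ordinary Gromov--Witten invariants of the components $\widehat N_k$ of $\widehat N$.
\end{cor}

\begin{example}
If the band is trivial, one can take $\lambda_{ij}=\mathrm{id}$ and $g_{ijk}$ central \cite[Section 3]{LSX}.
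Then $\widehat N=N\times\Irr(G)$, and Eq.~\eqref{eq:cocycle} says that $c$ is the image of $(g_{ijk})$ under the central characters.
This is the situation of \cite{AJT2, TT2}.
\end{example}

\begin{example}
Let $\tilde N\to N$ be a connected \'etale double covering.
Take $G=\Z/3$ and $g_{ijk}=1$, and let the $\lambda_{ij}$ be the signs which define $\tilde N$.
Then $\widehat N=N\sqcup\tilde N$ and $c$ is trivial, so that
\[ F_g^\XX=3^{2g-2}\big(F_g^N+F_g^{\tilde N}\big). \]
Thus a non trivial band brings in the invariants of a variety other than the base.
\end{example}

\begin{example}
A $B$-field can have the same effect as a band.
Let a finite abelian group $Q$ act on $N$, and let its character group $G$ act trivially.
Equip the $G$-gerbe $\XX=[N/(Q\times G)]$ over $[N/Q]$ with the $B$-field $b$ given by the cocycle $((h,\chi),(h',\chi'))\mapsto\chi(h')$.
Then $Q$ acts simply transitively on $\Irr(G)$, so $\hX=N$.
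The $B$-field $c$ is trivial, because it is pulled back from the case where $N$ is a point.
Hence $F_g^{\XX,b}=|Q|^{2g-2}F_g^N$.
This is the Gromov--Witten form of Vafa's principle that the orbifold of an orbifold by its quantum symmetry is the original theory \cite{Vafa}.
\end{example}

\subsection{Quasimaps}

The decomposition is also predicted for gauge theories in which a finite subgroup of the gauge group acts trivially \cite{HHPSA, Sharpe}.
We end by proving it for their quasimap invariants.

Let $1\to G\to H\to Q\to1$ be an extension of complex reductive groups, with $G$ finite.
Let $Q$ act on an irreducible affine variety $W$ with local complete intersection singularities, such that $\C[W]^Q=\C$.
Fix a character $\theta$ of $Q$ for which the stable and semistable loci coincide and are smooth and non empty.
Then $\XX=[W/H]$ is a $G$-gerbe over $\YY=[W/Q]$.
Its dual is the disjoint union of the stacks $\hX_k=[W/Q_k]$, where the $Q_k$ are the stabilizers of representatives of the orbits of $Q$ on $\Irr(G)$.

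A quasimap is a representable map from a twisted curve to one of these stacks, which sends all but finitely many points, including all nodes and markings, to the stable locus.
By Cheong--Ciocan-Fontanine--Kim \cite{CCK}, for each value of the stability parameter the stable quasimaps of a given class form a proper Deligne--Mumford stack.
It has the perfect obstruction theory $(R\pi_*f^*T)^\vee$ relative to the stack of twisted curves, where $T$ is the tangent complex.
The state spaces are those of the stable loci, and we define classes with $B$-field as in Section 4.

\begin{thm}
With $b$ trivial, the identity of Theorem~\ref{thm:main} holds for the stacks of stable quasimaps to $\XX$, $\YY$ and the $\hX_k$, for every value of the stability parameter.
\end{thm}

\begin{proof}
Sections 2 and 3 apply to these stacks.
In Section 4 we used the following four properties of the moduli problems, and we check each of them.

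First, nodes and markings must be sent to separated Deligne--Mumford stacks.
This is part of the definition of a quasimap.

Second, a representable lift of a map to $\YY$ must be stable exactly when that map is.
Stability depends on the coarse marked curve, on the degrees of the line bundle defined by $\theta$, and on the lengths of the base points.
The lengths are normalized orders of vanishing of semi-invariants.
The rings of semi-invariants of $H$ and $Q$ are equal, and that of $Q_k$ is integral over them.
So none of these data changes under lifting.

Third, the obstruction theory must be $(R\pi_*f^*T)^\vee$, with $T$ pulled back from $\YY$.
This holds because $\XX$ and $\hX$ are \'etale over $\YY$.

Fourth, the moduli stacks lying over a given class $\beta$ must be proper.
For $\XX$, the class of a lift is determined by $\beta$, since every line bundle on $\XX$ has a power which descends to $\YY$.
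For $\hX$, lifts are sections of a finite \'etale covering of a proper flat family of connected reduced curves, so they form a finite \'etale covering of $\MM(\YY)$.

Theorem~\ref{thm:push} therefore holds for quasimaps, and the proof of Theorem~\ref{thm:main} applies unchanged.
\end{proof}

\end{document}
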